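# Integrality over the invariants of semisimple Hopf algebras

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper proves Noether's integrality theorem for semisimple Hopf algebras acting on rings that satisfy no commutativity or finiteness condition. Let $H$ be a Hopf algebra of finite dimension $n$, for the moment over a field $K$. Let $A$ be an $H$-module algebra and $A^H$ its subalgebra of invariants. For commutative $A$, Skryabin [19, Th. 2.5, Prop. 2.7, Th. 6.2], improving on Zhu [23], showed that $A$ is integral over $A^H$ if $A$ has no nonzero $H$-stable nil ideals, or $\operatorname{char}K>0$, or $H$ is semisimple. (That paper uses coactions, so its Hopf algebra is our $H^*$.)

In a noncommutative ring the coefficients of an integral equation must be allowed to stand between the variables. Given a subring $R\subset A$, an *$R$-monomial of degree $l\ge0$* in $a_1,\dots,a_m\in A$ is a product $r_0a_{i_1}r_1\cdots a_{i_l}r_l$ with all $r_j\in R$. The ring $A$ is *fully integral of degree $m$* over $R$ if every product $a_1\cdots a_m$ is a sum of $R$-monomials in $a_1,\dots,a_m$ of degree less than $m$. It is *Schelter integral* over $R$ [18] if for each $a\in A$ some power $a^m$ is a sum of $R$-monomials in $a$ of smaller degree.

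Using a theorem of Paré and Schelter [14], Quinn [17] proved full integrality over the fixed ring of a finite group of invertible order. Montgomery [13, Ch. 4] asked whether integrality holds for every semisimple $H$. Later progress concerned algebras with a polynomial identity. Etingof [6] obtained integrality over central invariants for a class of such algebras. Eryashkin [5] proved Schelter integrality when $A$ is PI and $H$ is both semisimple and cosemisimple. This is the strongest answer to Montgomery's question that we know of; see the survey [20].

Our main result, Theorem 4.3, answers the question in full. *If $H$ is semisimple, then every $H$-module algebra $A$ is fully integral over $A^H$, of a degree that depends only on $\dim H$.* There is no restriction on $A$ or on the characteristic, and $H$ need not be cosemisimple. Conversely, if $H$ is not semisimple, Schelter integrality already fails for an action on a free algebra. So exactly one of the three sufficient conditions quoted from [19] remains sufficient without commutativity.

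Characteristic polynomials are not available in this setting. Their place is taken by Theorem 2.3, which implies that a product of $n$ stable subspaces of $A$ is spanned by products containing an invariant block. In particular, if $I$ is an $H$-stable one-sided ideal with $(I^H)^d=0$, then $I^{dn}=0$. This extends the Bergman–Isaacs theorem [2] to semisimple Hopf algebras, with the best possible exponent. The proof compares ranks of matrices over large tensor powers of an algebra.

Section 3 derives from this two facts about modules over the smash product $A\#H$. Tensoring with a finite dimensional $H$-module takes simple modules to semisimple ones, and essential submodules remain essential over $A$. The integrality theorem is deduced in section 4.

The same facts settle the question of Cohen and Fischman [3], [13, Question 4.4.7]. By Theorem 5.1, $A\#H$ is semiprime whenever $H$ is semisimple and $A$ is $H$-semiprime. Earlier answers required additional hypotheses on $H$ or on $A$, such as a chain condition [21] or a polynomial identity [11]; see [12].

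As in [19], the proofs are given over an arbitrary commutative base ring. This also yields the uniformity of the degree.

## 1. Preliminaries

From now on $K$ is a commutative ring, and $H$ is a Hopf algebra which is finitely generated and projective over $K$. We fix a positive integer $n$ bounding the rank of $H$ at every prime of $K$. We write $\otimes=\otimes_K$ and $\Delta h=\sum h'\otimes h''$. The counit is $\varepsilon$. The antipode is $\sigma$, and it is bijective [15, Prop. 4]. Algebras are associative and unital, and modules are left modules unless stated otherwise.

For an $H$-module $X$ put $X^H=\{x\in X\mid hx=\varepsilon(h)x\text{ for all }h\in H\}$. A *normalized integral* is an element $t\in H$ with $\varepsilon(t)=1$ and $ht=\varepsilon(h)t$ for all $h$. Over a field such an element exists if and only if $H$ is semisimple [13, Th. 2.2.1]. In general its existence means that $H^*$ is geometrically cosemisimple in the sense of [19, Cor. 5.4].

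**Lemma 1.1.** *Let $t$ be a normalized integral. Then $th=\varepsilon(h)t$ for all $h\in H$, and $X^H=tX$ for every $H$-module $X$. In particular, a surjection of $H$-modules is surjective on invariants.*

*Proof.* We have $\sigma(t)h=\sigma(\sigma^{-1}(h)t)=\varepsilon(h)\sigma(t)$. Hence $\sigma(t)=\sigma(t)t=t$, which gives the first assertion. The others hold because $tX\subset X^H$ and $t$ is the identity on $X^H$. $\square$

The action on an $H$-module algebra $A$ is written $h\cdot a$. Each $h$ acts as an endomorphism of the $A^H$-bimodule $A$. For $a,b\in A$ one has
$$
a(h\cdot b)=\sum h''\cdot\bigl((\sigma^{-1}(h')\cdot a)\,b\bigr),\qquad
(h\cdot b)a=\sum h'\cdot\bigl(b\,(\sigma(h'')\cdot a)\bigr).\tag{1.1}
$$
Thus $H\cdot L$ is an ideal whenever $L$ is, and the left annihilator of an $H$-stable ideal is $H$-stable. The algebra $A$ is *$H$-semiprime* if it has no nonzero nilpotent $H$-stable ideals. It is *$H$-prime* if $A\ne0$ and any product of two nonzero $H$-stable ideals is nonzero.

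The smash product $\Gamma=A\#H$ is $A\otimes H$ with the commutation rule $ha=\sum(h'\cdot a)h''$. Note that $A^H$ commutes with $H$ in $\Gamma$. A $\Gamma$-module is an $A$-module with an action of $H$ such that $h(av)=\sum(h'\cdot a)(h''v)$. If $M$ is a $\Gamma$-module and $X$ an $H$-module, then $M\otimes X$ is a $\Gamma$-module, with $A$ acting on $M$ and $H$ acting diagonally.

**Lemma 1.2.** *Multiplication $H\otimes A\to\Gamma$ is an isomorphism of right $A$-modules. Consequently $\Gamma$ is right $A$-projective, and every injective $\Gamma$-module is injective over $A$.*

*Proof.* For any $H$-module $X$ the map
$$
H\otimes X\to X\otimes H,\qquad h\otimes x\mapsto\sum h'x\otimes h''\tag{1.2}
$$
has inverse $x\otimes h\mapsto\sum h''\otimes\sigma^{-1}(h')x$. Take $X=A$. Restriction to $A$ preserves injectives because its left adjoint $\Gamma\otimes_A-$ is exact. $\square$

**Lemma 1.3.** *Let $M$ be a $\Gamma$-module, and let $B$ be the algebra of its $A$-linear endomorphisms, written on the right. Then $B$ is an $H$-module algebra under*
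$$
v(h\cdot f)=\sum h''\bigl((\sigma^{-1}(h')v)f\bigr),\qquad v\in M,\ f\in B,
$$
*and the elements of $B^H$ are $\Gamma$-linear.*

*Proof.* The formula defines an action of $H$ on all $K$-linear endomorphisms of $M$. If $f$ is $A$-linear, then
$$
(av)(h\cdot f)=\sum\bigl(h'''\sigma^{-1}(h'')\cdot a\bigr)\,h''''\bigl((\sigma^{-1}(h')v)f\bigr)=a\bigl(v(h\cdot f)\bigr),
$$
so $B$ is stable. The identity $\sum\sigma^{-1}(h'')h'=\varepsilon(h)1$ gives
$$
h(vf)=\sum(h'v)(h''\cdot f).
$$
This shows that invariant endomorphisms are $H$-linear. Applied to the definition of $h\cdot(fg)$, it gives $h\cdot(fg)=\sum(h'\cdot f)(h''\cdot g)$. Finally, $h\cdot1=\varepsilon(h)1$. $\square$

## 2. Invariants in products of stable submodules

In this section and the next, *$H$ is assumed to have a normalized integral $t$*. We begin with a statement of linear algebra.

**Lemma 2.1.** *Let $M$ and $W$ be finite dimensional vector spaces over a field, with $\dim W=n$. Let $V\subset\operatorname{End}M$ be a subspace, and let $U$ be an invertible operator on $M\otimes W$ such that*
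$$
\rho(v):=U(v\otimes1)U^{-1}\in V\otimes\operatorname{End}W\qquad\text{for all }v\in V.
$$
*Let $e\in\operatorname{End}W$ be an idempotent of rank one, regarded also as an operator on $M\otimes W$. Let $d\ge1$ and $m\ge dn$. Suppose that*
$$
z_0\,\rho(v_1)\,z_1\cdots\rho(v_m)\,z_m=0\tag{2.1}
$$
*whenever $v_i\in V$, $z_i\in\{e,1-e\}$, and at least $d+1$ of the $z_i$ equal $e$. Then $V^m=0$.*

*Proof.* Assume that $V^m\ne0$. For $k\ge1$ put
$$
M_k=M^{\otimes k},\qquad W_k=W^{\otimes k},\qquad V_k=V^{\otimes k}\subset\operatorname{End}M_k.
$$
By a *chain* we mean finite dimensional spaces $E_0,\dots,E_m$ together with operators
$$
x_i\in V_k\otimes\operatorname{Hom}(E_i,E_{i-1})\subset\operatorname{Hom}(M_k\otimes E_i,\,M_k\otimes E_{i-1}),\qquad 1\le i\le m.
$$
Put $\theta=1/(m+1)$. Let $\gamma_k$ be the least real number such that every chain satisfies
$$
\operatorname{rk}(x_1\cdots x_m)\le\gamma_k\prod_{j=0}^m(\dim E_j)^\theta.\tag{2.2}
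$$
The product $x_1\cdots x_m$ factors through each $M_k\otimes E_j$, so its rank is at most $\dim M_k\cdot\min_j\dim E_j$. On the other hand $V_k^m=(V^m)^{\otimes k}\ne0$, so some chain with all $E_j$ one-dimensional has nonzero product. Hence $\gamma_k$ exists and
$$
1\le\gamma_k\le\dim M_k.
$$

Take any chain. Regard $U^{\otimes k}$ as an operator on $M_k\otimes W_k$. Tensoring $x_i$ with the identity of $W_k$ and conjugating by $U^{\otimes k}$ gives an operator
$$
y_i:M_k\otimes W_k\otimes E_i\to M_k\otimes W_k\otimes E_{i-1}.
$$
Up to the order of tensorands, $y_i$ is a sum of operators
$$
\rho(v_1)\otimes\dots\otimes\rho(v_k)\otimes f,\qquad v_c\in V,\quad f\in\operatorname{Hom}(E_i,E_{i-1}).\tag{2.3}
$$
By the hypothesis on $\rho$, the $y_i$ form a chain on the spaces $W_k\otimes E_j$. The inner conjugating operators cancel in their product, so
$$
\operatorname{rk}(y_1\cdots y_m)=n^k\operatorname{rk}(x_1\cdots x_m).\tag{2.4}
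$$

For $S\subset\{1,\dots,k\}$ let $e_S\in\operatorname{End}W_k$ be the tensor product with $e$ in the places belonging to $S$ and $1-e$ in the others. These are orthogonal idempotents with sum $1$, and $e_S$ has rank $(n-1)^{k-|S|}$. Put
$$
p=\sum_{|S|>kd\theta}e_S,\qquad q=1-p.
$$
If $S_0,\dots,S_m$ all occur in $p$, then $\sum|S_i|>kd$. Some index $c$ therefore lies in at least $d+1$ of these sets. Expand $e_{S_0}y_1e_{S_1}\cdots y_me_{S_m}$ by means of (2.3). In each term the $c$th tensorand vanishes by (2.1). Thus $py_1p\cdots y_mp=0$. Inserting $1=p+q$ successively in the $m+1$ positions, we obtain
$$
y_1\cdots y_m=\sum_{i=0}^m(py_1)\cdots(py_i)\,q\,y_{i+1}\cdots y_m.\tag{2.5}
$$

Factor $q$ as the projection $W_k\to qW_k$ followed by the inclusion. Since $p$ and $q$ act on $W_k$ alone, the $i$th summand of (2.5) has the same rank as the product of a chain on the spaces $qW_k\otimes E_i$ and $W_k\otimes E_j$, $j\ne i$. This holds also for $i=0$ and $i=m$. Put $\lambda_k=n^{-k}\dim qW_k$. By (2.2) each summand has rank at most
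$$
\gamma_k\,n^k\lambda_k^\theta\prod_j(\dim E_j)^\theta.
$$
Together with (2.4) this gives
$$
\operatorname{rk}(x_1\cdots x_m)\le(m+1)\lambda_k^\theta\,\gamma_k\prod_j(\dim E_j)^\theta.
$$
The chain was arbitrary and $\gamma_k>0$, so the minimality of $\gamma_k$ implies
$$
(m+1)\lambda_k^\theta\ge1\qquad\text{for all }k.\tag{2.6}
$$

However,
$$
\lambda_k=\sum_{s\le kd\theta}\binom ks\Bigl(\frac1n\Bigr)^s\Bigl(1-\frac1n\Bigr)^{k-s}
$$
is a lower tail of a binomial distribution with mean $k/n$ and variance at most $k/4$. The number $\eta=1/n-d\theta$ is positive because $m+1>dn$. Chebyshev's inequality gives $\lambda_k\le1/(4k\eta^2)$, which contradicts (2.6) for large $k$. $\square$

**Remark.** The devices combined here come from other subjects. Matrices with entries in a space of operators are the blow-ups used in the theory of noncommutative rank [10]. Weighted geometric means of dimensions, studied on tensor powers, occur in Strassen's work on asymptotic spectra [22]. The decomposition (2.5), followed by a tail estimate, resembles the counting in the cap set theorem [4].

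**Proposition 2.2.** *Suppose that $K$ is a field and $B$ is a finite dimensional $H$-module algebra. If $I$ is an $H$-stable ideal of $B$ with $(I^H)^d=0$, then $I^{dn}=0$.*

*Proof.* We may assume $n=\dim H$. Take $M=B$ and $W=H^*$. Embed $B$ in $\operatorname{End}M$ by left multiplications, and take $V=I$. On $M\otimes W=\operatorname{Hom}_K(H,B)$ define
$$
(Uf)(h)=\sum h'\cdot f(h''),\qquad(ef)(h)=\varepsilon(h)f(t).
$$
The inverse of $U$ is given by $(U^{-1}f)(h)=\sum\sigma(h')\cdot f(h'')$. The operator $e$ comes from the map $\xi\mapsto\xi(t)\varepsilon$ on $H^*$, which is an idempotent of rank one because $\varepsilon(t)=1$.

For $b\in B$ the operator $\rho(b)=U(b\otimes1)U^{-1}$ satisfies
$$
(\rho(b)f)(h)=\sum(h'\cdot b)\,f(h'').
$$
In other words, it is left multiplication by $\sum_\alpha(h_\alpha\cdot b)\otimes\xi_\alpha$ in the algebra $B\otimes H^*$, where $\{h_\alpha\}$ and $\{\xi_\alpha\}$ are dual bases. Hence $\rho(I)\subset I\otimes\operatorname{End}W$. The same formula gives
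$$
e\rho(b)e=(t\cdot b)\otimes e.
$$

Now expand the factors $1-e$ in the left side of (2.1), with $m=dn$. Every resulting term contains $e$ at least $d+1$ times. Since $\rho$ is multiplicative, each term has a factor
$$
e\rho(b_1)e\cdots\rho(b_d)e=(t\cdot b_1)\cdots(t\cdot b_d)\otimes e
$$
with $b_i\in I$. This factor is zero by hypothesis, so Lemma 2.1 applies. $\square$

We return to an arbitrary $K$. Let $T=\bigoplus_{l\ge0}T_l$, with $T_l=H^{\otimes l}$, be the tensor algebra of the left regular $H$-module. It is an $H$-module algebra under the diagonal action. Put $T_+=\bigoplus_{l>0}T_l$.

In the next statement $H^{\otimes m}$ carries its componentwise multiplication. For $0\le i<j\le m$ let $t_{ij}\in H^{\otimes m}$ have the iterated coproduct of $t$ in the places $i+1,\dots,j$ and $1$ elsewhere.

**Theorem 2.3.** *If $d\ge1$ and $m\ge dn$, then*
$$
H^{\otimes m}=\sum_{0\le i_0<\dots<i_d\le m}t_{i_0i_1}t_{i_1i_2}\cdots t_{i_{d-1}i_d}\,H^{\otimes m}.\tag{2.7}
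$$
*Consequently, for any $H$-modules $X_1,\dots,X_m$, the module $X_1\otimes\dots\otimes X_m$ is the sum of the images of*
$$
X_{0i_0}\otimes X_{i_0i_1}^H\otimes\dots\otimes X_{i_{d-1}i_d}^H\otimes X_{i_dm},\qquad 0\le i_0<\dots<i_d\le m,
$$
*where $X_{ij}=X_{i+1}\otimes\dots\otimes X_j$ and $X_{ii}=K$.*

*Proof.* The $K$-module $H^{\otimes m}$ is finitely generated. By Nakayama's lemma it suffices to prove (2.7) modulo each maximal ideal of $K$, so we may assume that $K$ is a field.

Let $Q$ be the ideal of $T$ generated by $T_{m+1}$ and $(T_+^H)^d$. It is graded and $H$-stable, and $B=T/Q$ is finite dimensional. By Lemma 1.1 the image $I$ of $T_+$ in $B$ satisfies $(I^H)^d=0$. Proposition 2.2 gives $I^m=0$, that is, $T_m\subset Q$. Since $T_l^H=t\cdot T_l$, the degree $m$ component of $Q$ is exactly the right side of (2.7).

For the last assertion, express $1\in H^{\otimes m}$ according to (2.7) and let it act on $X_1\otimes\dots\otimes X_m$. $\square$

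**Corollary 2.4.** *Let $I$ be an $H$-submodule of an $H$-module algebra, with $I^2\subset I$. If $(I^H)^d=0$, then $I^{dn}=0$.*

*Proof.* Take $m=dn$ and all $X_i=I$ in Theorem 2.3. The multiplication maps $I^{\otimes l}\to I$ are $H$-linear, so they send invariants into $I^H$. $\square$

**Remark.** The exponent cannot be lowered. Grade $K[y]/(y^{dn})$ by $\mathbb Z/n\mathbb Z$ with $\deg y=1$, let $H$ be the dual of the group algebra, and take $I=(y)$.

For $K=\mathbb Z[1/|G|]$ and $H=KG$, Corollary 2.4 is the theorem of Bergman and Isaacs [2] with the exponent $d\,|G|$, for every finite group $G$. Nilpotency statements of this kind for Hopf actions were studied by Bahturin and Linchenko [1] in connection with polynomial identities.

In the commutative setting of [19], Theorem 2.3 yields degree bounds. For finite groups of invertible order they are due to Fleischmann [7] and Fogarty [8].

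**Corollary 2.5.** *Let $A$ be an $H$-module algebra generated by an $H$-submodule $V$, and suppose that $A^H$ is central. Then $A=\sum_{l<n}A^HV^l$, and the algebra $A^H$ is generated by the $(V^l)^H$ with $l\le n$.*

*Proof.* For $l\ge n$ apply Theorem 2.3 with $d=1$ to the first $n$ factors of $V^l$. By centrality,
$$
V^l=\sum_{s=1}^n(V^s)^HV^{l-s}.
$$
Acting by $t$ gives $(V^l)^H=\sum_{s=1}^n(V^s)^H(V^{l-s})^H$. Since $A^H=\sum_l(V^l)^H$, both assertions follow by induction on $l$. $\square$

## 3. Simple modules and essential submodules

Let $A$ be any $H$-module algebra, and put $R=A^H$ and $\Gamma=A\#H$. Call an $H$-module $X$ *finite* if it is finitely generated and projective over $K$. Its dual $X^*$ is then a finite $H$-module under $(h\xi)(x)=\xi(\sigma(h)x)$. The element $\sum x_\alpha\otimes\xi_\alpha\in X\otimes X^*$ corresponding to $\operatorname{id}_X$ is invariant.

**Proposition 3.1.** *If $S$ is a simple $\Gamma$-module and $X$ is a finite $H$-module, then $S\otimes X$ is a semisimple $\Gamma$-module.*

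*Proof.* Call a simple module $S$ *bad* if $S\otimes X$ fails to be semisimple for some finite $X$. Consider such a pair. For $0\ne s\in S$ we have $S=A(Hs)$, so $S\otimes X$ is finitely generated. Its socle is proper, and therefore lies in a maximal submodule. This gives an epimorphism $\varphi:S\otimes X\to S'$ onto a simple module. It does not split, since it kills the socle.

The map
$$
S\to S'\otimes X^*,\qquad s\mapsto\sum\varphi(s\otimes x_\alpha)\otimes\xi_\alpha
$$
is $\Gamma$-linear and nonzero, hence injective. Thus $S\otimes X$ embeds in $S'\otimes(X^*\otimes X)$, and $S'$ is bad too.

If a bad module $S_0$ exists, we can therefore find simple modules $S_i$, finite modules $X_i$ and nonsplit epimorphisms
$$
\varphi_i:S_{i-1}\otimes X_i\to S_i,\qquad i=1,\dots,n.
$$
They compose to give epimorphisms $\Phi_{ij}:S_i\otimes X_{ij}\to S_j$ for $i<j$.

Let $z\in X_{ij}^H$. The map $s\mapsto\Phi_{ij}(s\otimes z)$ is the composite of a $\Gamma$-linear map $S_i\to S_{j-1}\otimes X_j$ with $\varphi_j$. If it were nonzero, it would be an isomorphism $S_i\to S_j$, and $\varphi_j$ would split. So it is zero.

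It follows that $\Phi_{0n}$ vanishes on the image of $S_0\otimes X_{0i}\otimes X_{ij}^H\otimes X_{jn}$ for all $i<j$. Theorem 2.3 with $d=1$ gives $\Phi_{0n}=0$, contradicting $S_n\ne0$. $\square$

We write $\operatorname{Jac}$ for the Jacobson radical.

**Lemma 3.2.** *Let $I$ be an $H$-stable ideal of $A$ such that $1-c$ is invertible in $A$ for all $c\in I^H$. Then $I\subset\operatorname{Jac}\Gamma$. In particular, $I$ contains no nonzero idempotent.*

*Proof.* Let $S$ be a simple $\Gamma$-module and $s\in S^H$. Then $h(as)=(h\cdot a)s$ for all $a\in A$, so $Is$ is a $\Gamma$-submodule. If $Is\ne0$, then $s=cs$ for some $c\in I$. Applying $t$ gives $s=(t\cdot c)s$, which forces $s=0$, a contradiction. Thus $I$ annihilates the invariants of every simple module, and hence those of every semisimple module.

By Proposition 3.1 this applies to $S\otimes H^*=\operatorname{Hom}_K(H,S)$. Here $A$ acts on the values of a function, while $(gf)(h)=\sum g'f(\sigma(g'')h)$ for $g\in H$. For any $s\in S$ the function $h\mapsto hs$ is invariant, so $I$ annihilates it. Evaluating at $1$ gives $Is=0$. Hence $I$ annihilates every simple $\Gamma$-module. $\square$

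Recall that a submodule is *essential* if it meets every nonzero submodule nontrivially. Finite intersections of essential submodules are essential, as are their preimages under homomorphisms.

**Proposition 3.3.** *An essential $\Gamma$-submodule $N$ of a $\Gamma$-module $M$ is also essential as an $A$-submodule.*

*Proof.* Replacing $M$ by its injective hull, we may assume that $M$ is injective over $\Gamma$. Let $B$ be as in Lemma 1.3, and put
$$
I=\{f\in B\mid Nf=0\}.
$$
This is an $H$-stable right ideal of $B$. It is therefore an $H$-stable ideal of the $H$-module algebra $B'=K1+I$.

Let $c\in I^H$. The endomorphism $1-c$ is $\Gamma$-linear and is the identity on $N$. Its kernel meets $N$ trivially, so it is zero. Its image is then an injective $\Gamma$-module containing $N$, hence an essential direct summand of $M$, hence all of $M$. The inverse of $1-c$ is again the identity on $N$, so it lies in $1+I\subset B'$. Lemma 3.2, applied to $B'$, shows that $I$ has no nonzero idempotent.

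By Lemma 1.2, $M$ is injective over $A$. Thus $M=N'\oplus N''$ as an $A$-module, where $N'$ is an $A$-injective hull of $N$. The projection onto $N''$ is an idempotent in $I$. Hence $N''=0$. $\square$

**Remark.** For skew group rings Proposition 3.3 is the essential version of Maschke's theorem; see Passman [16]. The proof in that case intersects the translates of an $A$-submodule under the group, and is not available for a general $H$. For an analogue of Proposition 3.1 in finite module categories over a fusion category, see [9, §4].

**Proposition 3.4.** *Let $M$ be an $A$-module. Every essential $R$-submodule $E$ of $M$ contains an essential $A$-submodule of $M$.*

*Proof.* Put $\widetilde M=\Gamma\otimes_AM\cong H\otimes M$. Define $\iota,\kappa:M\to\widetilde M$ by $\iota(v)=1\otimes v$ and $\kappa(v)=t\otimes v$. Both maps are injective, as one sees by applying $\varepsilon\otimes\operatorname{id}$. The map $\iota$ is $A$-linear. The map $\kappa$ is $R$-linear, and its image is $t\widetilde M$ by Lemma 1.1. Consider the $\Gamma$-submodule
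$$
N=\{w\in\widetilde M\mid t\Gamma w\subset\kappa(E)\}.
$$

Let $Z\subset\widetilde M$ be a nonzero $\Gamma$-submodule. If $tZ=0$, then $Z\subset N$. Otherwise $tZ$ is a nonzero $R$-submodule of $\kappa(M)$, so it contains a nonzero $w\in\kappa(E)$. Since $w$ is invariant,
$$
t\Gamma w=t(Aw)=(t\cdot A)w=Rw\subset\kappa(E),
$$
and $w\in Z\cap N$. Thus $N$ is essential over $\Gamma$.

By Proposition 3.3, $N$ is essential over $A$. So $\iota^{-1}(N)$ is an essential $A$-submodule of $M$. If $v\in\iota^{-1}(N)$, then $\kappa(v)=t\iota(v)\in\kappa(E)$, whence $v\in E$. $\square$

**Corollary 3.5.** *If $A\ne0$, every essential $R$-subbimodule $E$ of $A$ contains a nonzero $H$-stable ideal of $A$.*

*Proof.* Put $E'=\{a\in A\mid H\cdot a\subset E\}$. This is the intersection of the preimages of $E$ under finitely many generators of the $K$-module $H$. These act as $R$-bimodule endomorphisms, so $E'$ is an essential subbimodule.

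The algebra $A\otimes A^{\rm op}$ is a module algebra over $H\otimes H^{\rm cop}$. This Hopf algebra is finitely generated projective over $K$ and has the normalized integral $t\otimes t$. By Lemma 1.1 the invariants form the image of $R\otimes R^{\rm op}$. Proposition 3.4, applied to the $A\otimes A^{\rm op}$-module $A$, gives a nonzero ideal $L\subset E'$. By (1.1), $H\cdot L$ is a nonzero $H$-stable ideal, and it lies in $E$. $\square$

## 4. Full integrality over the invariants

An element of $A$ and the invariants generate a subalgebra which is usually not $H$-stable. The next lemma handles such subalgebras: no stability is required of $D$.

**Lemma 4.1.** *Suppose that $H$ has a normalized integral and $A$ is $H$-prime. Let $I$ be a nonzero $H$-stable ideal of $A$, and let $D$ be any $A^H$-subbimodule of $A$. Then there is a nonzero $H$-stable ideal $L$ of $A$ with $L\cap D\subset I^HD$.*

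*Proof.* The right annihilator $Y$ of $I^H$ in $A$ is an $H$-stable right ideal. We have
$$
\bigl((Y\cap I)^H\bigr)^2\subset I^HY=0.
$$
By Corollary 2.4 the right ideal $Y\cap I$ is nilpotent. So is the $H$-stable ideal $A(Y\cap I)$, whence $Y\cap I=0$. Then $(AY)I=0$, and $H$-primeness gives $Y=0$.

Choose an $A^H$-subbimodule $D'\subset A$ maximal subject to $D\cap D'=0$. Then $E=D\oplus D'$ is essential. For every nonzero subbimodule $Z$ of $A$, the equality $Y=0$ gives
$$
0\ne I^H(Z\cap E)\subset Z\cap I^HE.
$$
Hence the subbimodule $I^HE=I^HD\oplus I^HD'$ is essential too. By Corollary 3.5 it contains a nonzero $H$-stable ideal $L$. Finally, $L\cap D\subset I^HE\cap D=I^HD$. $\square$

Consider again the tensor algebra $T$ of section 2. Let $x\in T_1=H$ be the identity element of $H$, so that $x^m=1\otimes\dots\otimes1\in T_m$. Let $D\subset T$ be the subalgebra generated by $x$ and $T^H$. Let $J=DT_+^HD$ be the ideal of $D$ generated by the invariants of positive degree.

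**Proposition 4.2.** *For each $n$ there is a positive integer $m(n)$ with the following property. For every $K$, and every $H$ of rank at most $n$ having a normalized integral, $x^{m(n)}\in J$.*

*Proof.* We first fix $K$ and $H$ and show that some power of $x$ lies in $J$. Suppose not. By Zorn's lemma there is an $H$-stable ideal $P$ of $T$ maximal subject to
$$
x^m\notin J+P\qquad\text{for all }m\ge1.\tag{4.1}
$$
Every $H$-stable ideal properly containing $P$ contains an element $x^m-u$ with $m\ge1$ and $u\in J$. Such elements form a multiplicatively closed set, because $J$ is an ideal of $D$ and $x\in D$. None of them lies in $P$. Therefore $A=T/P$ is $H$-prime.

Denote images in $A$ by a bar. The $H$-stable ideal $I=\overline{T_+}$ is nonzero, since $x\notin P$. By Lemma 1.1, $A^H$ and $I^H$ are the images of $T^H$ and $T_+^H$. Thus $\overline D$ is an $A^H$-subbimodule of $A$, and $I^H\overline D\subset\overline J$.

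Lemma 4.1 gives a nonzero $H$-stable ideal $L$ of $A$ with $L\cap\overline D\subset\overline J$. By the maximality of $P$, the ideal $L$ contains some $\overline x^{\,m}-\overline u$ with $u\in J$. This element lies in $\overline D$, so $\overline x^{\,m}\in\overline J$. This contradicts (4.1).

It remains to bound the exponent in terms of $n$. If there is no bound, then for every $s\ge1$ there is a pair $K_s,H_s$ satisfying the hypotheses for which $x^s\notin J$. Since $T^H=t\cdot T$, the formation of $J$ commutes with localization of the base ring. Membership in a submodule is a local condition, so we may take each $K_s$ to be local. Then $H_s$ is free. Retain an infinite set of indices $s$ for which its rank has the same value $r\le n$.

Choose bases of the $H_s$ and put $K=\prod K_s$. The structure constants of the $H_s$, together with the coordinates of their normalized integrals, define a Hopf algebra $H$ over $K$. It is free of rank $r$, has a normalized integral, and satisfies $K_s\otimes H\cong H_s$.

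By the first part, $x^m\in J$ holds for this $H$ and some $m$. Base change sends $x$ to $x$ and invariants to invariants, so the same relation holds for each $H_s$. For a retained index $s\ge m$ this gives $x^s\in J$, a contradiction. $\square$

**Theorem 4.3.** *Let $H$ be a Hopf algebra over a commutative ring $K$, finitely generated and projective of rank at most $n$. The following conditions are equivalent:*

(i) *$H$ has a normalized integral (over a field: $H$ is semisimple);*

(ii) *every $H$-module algebra $A$ is fully integral of degree $m(n)$ over $A^H$;*

(iii) *every $H$-module algebra $A$ is Schelter integral over $A^H$;*

(iv) *the tensor algebra $T$ is Schelter integral over $T^H$.*

*When they hold, every product $a_1\cdots a_m$ of $m=m(n)$ elements of $A$ is a sum of terms*
$$
r_0a_{i_1}r_1\cdots a_{i_l}r_l\qquad\text{with}\quad l<m,\quad i_1<\dots<i_l,\quad r_0,\dots,r_l\in A^H.\tag{4.2}
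$$

*Proof.* (i)$\Rightarrow$(ii). The subalgebra $T^H$ is graded. By Proposition 4.2, $x^m$ is therefore a sum of products of total degree $m$ in which each factor is either $x$ or a homogeneous invariant of positive degree. Each product has at least one factor of the second kind.

Given $a_1,\dots,a_m\in A$, define for $0\le i<j\le m$
$$
\mu_{ij}:T_{j-i}\to A,\qquad h_{i+1}\otimes\dots\otimes h_j\mapsto(h_{i+1}\cdot a_{i+1})\cdots(h_j\cdot a_j).
$$
These maps are $H$-linear, so they send invariants into $A^H$. Moreover $\mu_{i-1,i}(x)=a_i$, and
$$
\mu_{ik}(uv)=\mu_{ij}(u)\,\mu_{jk}(v)\qquad\text{for }u\in T_{j-i},\ v\in T_{k-j}.
$$
Apply $\mu_{0m}$ to the expression for $x^m$. The left side becomes $a_1\cdots a_m$. Each term on the right arises from this product by replacing one or more disjoint nonempty blocks of consecutive factors with invariants. It therefore has the form (4.2).

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are immediate.

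(iv)$\Rightarrow$(i). The values of $\varepsilon$ on the invariants of the regular module $H$ form an ideal $\mathfrak a$ of $K$. We must show that $\mathfrak a=K$. Let $\pi:T\to(K/\mathfrak a)[y]$ be the algebra homomorphism sending $h\in T_1$ to $\varepsilon(h)y$.

For $l\ge1$ the map $\operatorname{id}\otimes\varepsilon^{\otimes(l-1)}:T_l\to H$ is $H$-linear. Hence $\varepsilon^{\otimes l}(T_l^H)\subset\mathfrak a$, and $\pi(T^H)$ consists of constants. Applying $\pi$ to an integral equation for $x$, we express a power of $y$ as a polynomial of smaller degree. This is possible only if $K/\mathfrak a=0$. $\square$

**Remarks.** The substance of the theorem is (i)$\Rightarrow$(ii). The converse is elementary, and the necessity of semisimplicity for related properties was already observed in [1]. Over a field $T$ is a domain. So in the noncommutative case neither the absence of nilpotent elements nor positive characteristic can replace (i).

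Unlike the exponents in section 2, the number $m(n)$ is obtained without an explicit estimate. We also leave open whether the sufficient condition in [19] involving a total integral, which concerns one particular algebra over a possibly nonsemisimple $H$, extends to noncommutative algebras.

## 5. Radicals of smash products

The results of section 3 also determine the behaviour of radicals under passage to $A\#H$. Once Proposition 3.3 is known, semiprimeness follows by the argument used for groups in [16].

**Theorem 5.1.** *Suppose that $H$ has a normalized integral, and let $A$ be any $H$-module algebra.*

(i) *If $A$ is $H$-semiprime, then $A\#H$ and $A^H$ are semiprime.*

(ii) *$\operatorname{Jac}(A\#H)=I\#H$, where $I$ is the largest $H$-stable ideal of $A$ contained in $\operatorname{Jac}A$.*

*Proof.* Put $\Gamma=A\#H$. Since $h\cdot a=\sum h'a\,\sigma(h'')$ in $\Gamma$, every ideal of $\Gamma$ meets $A$ in an $H$-stable ideal.

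(i) Let $N$ be an ideal of $\Gamma$ with $N^2=0$. Its right annihilator $L$ is an ideal of $\Gamma$. For a nonzero left ideal $Z$, either $NZ=0$ and $Z\subset L$, or $0\ne NZ\subset Z\cap L$. So $L$ is an essential left ideal. By Proposition 3.3 it is essential in $\Gamma$ as a left $A$-submodule. Hence the $H$-stable ideal $L_0=L\cap A$ is an essential left ideal of $A$.

The left annihilator $Y$ of $L_0$ in $A$ is an $H$-stable ideal, and $(Y\cap L_0)^2=0$. Thus $Y\cap L_0=0$, and so $Y=0$. By Lemma 1.2, $\Gamma$ embeds in a free right $A$-module. As $NL_0=0$, all coordinates of elements of $N$ lie in $Y$. Hence $N=0$.

Next let $C$ be an ideal of $A^H$ with $C^2=0$. The $H$-stable right ideal $CA$ has invariants $t\cdot(CA)=C$. It is nilpotent by Corollary 2.4. Then $ACA$ is a nilpotent $H$-stable ideal, so $C=0$.

(ii) Lemma 3.2 gives $I\subset\operatorname{Jac}\Gamma$. Every simple $A$-module $S_0$ embeds in a simple $\Gamma$-module, namely in any simple quotient of the nonzero cyclic module $\Gamma\otimes_AS_0$. So the $H$-stable ideal $A\cap\operatorname{Jac}\Gamma$ lies in $\operatorname{Jac}A$. Therefore $A\cap\operatorname{Jac}\Gamma=I$.

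Let $u=\sum h_\alpha a_\alpha\in\operatorname{Jac}\Gamma$, with $h_\alpha\in H$ and $a_\alpha\in A$, and let $S$ be a simple $\Gamma$-module. By Proposition 3.1, $u$ annihilates $S\otimes H$. For $s\in S$ the element $u(s\otimes1)$ is the image of $\sum h_\alpha\otimes a_\alpha s$ under the bijection (1.2). Hence $\sum h_\alpha\otimes a_\alpha s=0$.

It follows that, for every $\xi\in H^*$, the element $\sum\xi(h_\alpha)a_\alpha$ annihilates all simple $\Gamma$-modules, and so lies in $I$. Using a finite dual basis of the projective $K$-module $H$, we conclude that $u\in HI=I\#H$. $\square$
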